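# Non-Structural Subtype Entailment, Overlaps of Words, and Nielsen Transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set of subtype constraints entails an inequality if every solution of the constraints satisfies it. In the non-structural subtype order, a least type ⊥ and a greatest type ⊤ allow types of different shapes to be compared. Decidability of entailment for this order has been open since 1996, even for types built from ⊥, ⊤ and a single binary constructor. We show that entailment is decidable for every signature with one non-constant constructor, of any arity and variance, and a finite lattice of base types. This includes the function types of Amadio and Cardelli, and holds over finite, recursive and infinite types.

We first reduce the problem to finding a word of a regular language that avoids certain overlaps with itself. We then search for such a word with a Nielsen transformation that carries regular constraints along, resembling the approach of Lin and Majumdar to quadratic word equations. Our transformation enlarges the alphabet. We prove that a computably bounded number of letters always suffices, which makes the proof graph finite.

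## 1. Introduction

Type inference in the presence of subtyping produces large sets of inequalities between types. To simplify such a set $C$, one has to know whether an inequality $\sigma\le\tau$ holds in every solution of $C$. This is the *subtype entailment* problem.

The difficulty of the problem depends on the order. In *structural* subtyping, only types of the same shape are comparable, and Henglein and Rehof showed that entailment is coNP-complete for finite types and PSPACE-complete for recursive types [HR97, HR98]. In *non-structural* subtyping [AC93], there are a least type ⊥ and a greatest type ⊤. Satisfiability is well understood for this order [PO95, PWO97]. Entailment was raised in 1996 by Pottier [Pot96] and by Trifonov and Smith [TS96], whose algorithms are sound but incomplete. It is PSPACE-hard [HR98], and its decidability is Problem 16 on the TLCA list of open problems [TLCA].

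Only restricted cases are known to be decidable. Niehren and Priesnitz settled the case in which ⊥ and ⊤ do not occur in the constraints [NP99]. Su et al. settled the case of unary constructors, and showed that the full first-order theory is undecidable with a binary one [SANPT02]. The work closest to ours is [NP03]. It treats the signature $\{\bot,f,\top\}$ and proves entailment equivalent to a universality problem for automata extended with word equations. To the best of our knowledge, decidability has remained open even for this signature.

In this paper, we settle that question. We also allow contravariant arguments and base types.

**Theorem 1.1.** *Non-structural subtype entailment is decidable for every signature with one non-constant constructor. This holds over finite types, over recursive types, and over arbitrary types.*

Our method has parallels with the work of Lin and Majumdar on quadratic word equations [LM21]. They use the Nielsen transformation to build a finite proof graph, carry the side constraints along its edges (with the monoid technique of [DR99] for regular constraints), and summarise unboundedly many steps in a decidable theory. We study the *negation* of their running example, the conjugacy equation $xy=yz$.

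The first step is a reduction, which is essentially that of [NP03]. A counterexample to entailment is a path $w$ at which the two types are wrongly ordered. A path can be realised by a solution exactly when it lies in a regular language and has no factorisation $w=pxy$ that satisfies both $\exists z\,(xy=yz)$ and a regular side condition. Since all factorisations must be excluded, algorithms for the satisfiability of word equations do not apply.

The second step is a Nielsen transformation for this condition. After reversing the word, we cancel its first letter and group the remaining letters into blocks. The result is a problem of the same kind over the same set of states. The blocks can be arbitrarily long, but their possible effects can be computed with synchronous automata.

For quadratic equations the proof graph is finite because equations never grow. Here the alphabet does grow, and our main technical contribution is to bound it. If many different letters follow nested borders of a witness, then one of them can be exchanged for the others in a way that removes overlaps. Hence the letters of a suitably minimal witness are organised in a tree of bounded depth, and this tree can be folded to bounded size.

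The resulting procedure is not elementary. It also does not cover signatures that mix two different non-constant constructors (see Remark 4.5).

## 2. Preliminaries

**General notation:** The signs $+$ and $-$ are multiplied as usual. For a preorder $\le$, we write $\le^{+}$ for $\le$ and $\le^{-}$ for $\ge$.

**Words and automata:** The empty word is $\varepsilon$. For a word $t=t_0\cdots t_n$, we write $t[0,i)$ for its prefix of length $i$. A *prefix code* is a set of nonempty words none of which is a proper prefix of another. For a deterministic finite automaton (DFA) $(Q,\delta,q_0,F)$, we abbreviate $\delta(q_0,w)$ to $\delta(w)$.

A relation on words is *synchronous* if it is accepted by a finite automaton that reads all components in parallel from the left, with shorter words padded at the end. Synchronous relations are effectively closed under Boolean operations and under adding unconstrained components. Their emptiness is decidable.

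**Types:** A *signature* consists of:

- a finite lattice $\Lambda$ of labels, with least element ⊥ and greatest element ⊤;
- a label $f\notin\{\bot,\top\}$, the *constructor*, which is comparable only with itself, ⊥ and ⊤;
- a finite nonempty set $A$ of argument positions, and a variance $\mathrm{pol}:A\to\{+,-\}$.

We extend $\mathrm{pol}$ multiplicatively to $A^*$. Product types have variances $(+,+)$, and function types have variances $(-,+)$.

A *type* is a map $T$ from a nonempty prefix-closed set $\mathrm{dom}(T)\subseteq A^*$ to $\Lambda$ such that, for $w\in \mathrm{dom}(T)$ and $a\in A$, we have $wa\in\mathrm{dom}(T)$ iff $T(w)=f$. It is *finite* if its domain is finite, and *recursive* if it has finitely many distinct subtrees. The subtype order is

$$S\le T\quad\text{iff}\quad S(w)\le^{\mathrm{pol}(w)}T(w)\ \text{ for all } w\in\mathrm{dom}(S)\cap\mathrm{dom}(T).$$

This is a partial order. A type that lies between two types with root $f$ also has root $f$. For types with root $f$, we have $S\le T$ iff their $a$-subtrees are related by $\le^{\mathrm{pol}(a)}$ for every $a\in A$.

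**Subtype constraints:** We represent terms by graphs. A *constraint set* $C$ consists of a finite acyclic graph and a set of inequalities $u\le v$ between its nodes. A node is either a *variable* or carries a label from $\Lambda$. A node $u$ labelled $f$, called an *$f$-node*, has a child $u_a$ for each $a\in A$. Other nodes have no children.

A *solution* $\theta$ maps nodes to types so that:

- for a labelled node $u$, the root of $\theta(u)$ has the label of $u$;
- for an $f$-node $u$, the $a$-subtree of $\theta(u)$ is $\theta(u_a)$;
- $\theta(u)\le\theta(v)$ for each inequality $u\le v$ of $C$.

For nodes $\sigma,\tau$ of the graph, $C$ *entails* $\sigma\le\tau$ if $\theta(\sigma)\le\theta(\tau)$ for every solution $\theta$. Entailment over finite or recursive types is defined by restricting the solutions accordingly.

## 3. Solving Subtype Constraints

We begin with the standard closure method for satisfiability (cf. [PO95, PWO97]). We include a proof, because we need the form of the solution later.

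Let $\le_C$ be the least preorder on nodes that contains the inequalities of $C$ and is closed under *decomposition*: if $u\le_C v$ are $f$-nodes, then $u_a\le_C^{\mathrm{pol}(a)}v_a$ for all $a\in A$. Call $C$ *consistent* if, whenever $u\le_C v$ are labelled nodes, the label of $u$ is at most the label of $v$.

For a set $Z$ of nodes, ${\uparrow}Z$ and ${\downarrow}Z$ denote its upward and downward closures under $\le_C$. We also put $Z_a=\{u_a : u\in Z \text{ is an } f\text{-node}\}$.

**Proposition 3.1.** *A constraint set $C$ has a solution iff it is consistent. In that case one can compute a solution $\theta_C$ in recursive types such that $\mathrm{dom}(\theta_C(u))\subseteq\mathrm{dom}(\theta(u))$ for every solution $\theta$ and every node $u$.*

*Proof.* Every solution respects $\le_C$, so consistency is necessary. Suppose that $C$ is consistent.

A *bound* is a pair $(L,U)$ of sets of nodes with $u\le_C v$ for all $u\in L$ and $v\in U$. Its *$a$-successor* is

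$$({\downarrow}L_a,\,{\uparrow}U_a)\ \text{ if }\mathrm{pol}(a)=+,\qquad ({\downarrow}U_a,\,{\uparrow}L_a)\ \text{ if }\mathrm{pol}(a)=-.$$

By decomposition, this is again a bound. The *label* of $(L,U)$ is

1. $f$, if both $L$ and $U$ contain an $f$-node;
2. ⊤, if $L$ contains an $f$-node and $U$ does not;
3. the join of the labels in $L$, if $L$ contains no $f$-node.

The join in case 3 is not $f$, because only ⊥ lies strictly below $f$. In all cases the label is at least every label in $L$; in case 1 this uses consistency. Unfolding successors at bounds labelled $f$ gives a recursive type $T(L,U)$.

Let $(L,U)$ and $(L',U')$ be bounds with $L\subseteq L'$ and $U\supseteq U'$. In each of the three cases, the label of the first is at most the label of the second. Their $a$-successors satisfy the same inclusions if $\mathrm{pol}(a)=+$, and the reverse inclusions otherwise. By induction on paths, $T(L,U)\le T(L',U')$.

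Put $\theta_C(u)=T({\downarrow}u,{\uparrow}u)$. By the previous paragraph, $\theta_C$ satisfies the inequalities. If $u$ is labelled, consistency shows that $({\downarrow}u,{\uparrow}u)$ has the label of $u$. If $u$ is an $f$-node, decomposition shows that the $a$-successor of this bound is $({\downarrow}u_a,{\uparrow}u_a)$. Hence $\theta_C$ is a solution.

Finally, let $\theta$ be any solution, and let $w\in\mathrm{dom}(\theta_C(u))$ lead to the bound $(L,U)$. By induction on $w$, the subtree of $\theta(u)$ at $w$ exists, is above $\theta(v)$ for all $v\in L$, and is below $\theta(v)$ for all $v\in U$. Indeed, in case 1 this subtree lies between two types with root $f$. It therefore has root $f$, and the inequalities pass to its children. ∎

In particular, $C$ has a solution in finite types iff it is consistent and all types $\theta_C(u)$ are finite. This condition is decidable.

Closure does not suffice for entailment. Examples of the following kind are discussed in [NP03].

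**Example 3.2.** Let $\Lambda=\{\bot,f,\top\}$. If $f$ is unary and covariant, then $\{\xi\le f(\zeta),\ f(\xi)\le\zeta\}$ entails $\xi\le\zeta$, as we verify in Example 4.4. This inequality is not in the closure. In contrast, $\{\xi\le\zeta\times\zeta,\ \xi\times\xi\le\zeta\}$ does not entail $\xi\le\zeta$. It has the solution

$$\xi=(\bot\times\top)\times\bot,\qquad \zeta=(\top\times\bot)\times\top,$$

in which the two types are wrongly ordered at the path $12$.

## 4. Reduction to Overlap Avoidance

In this section, we reduce non-entailment to the following problem.

> **Overlap Avoidance**
>
> **Instance:** A DFA $(Q,\delta,q_0,F)$ and a relation $R\subseteq Q\times Q$.
>
> **Question:** Is there an accepted word $w$ that has no factorisation $w=pxy$ in which $x\ne\varepsilon$, the word $y$ is a prefix of $xy$, and $(\delta(p),\delta(px))\in R$?

Note that $y$ is a prefix of $xy$ iff $xy=yz$ for some $z$. An inconsistent constraint set entails everything, so we consider only consistent ones.

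**Theorem 4.1.** *Given a consistent constraint set $C$ and nodes $\sigma,\tau$, one can compute finitely many instances of Overlap Avoidance such that the following are equivalent:*

1. *one of the instances is positive;*
2. *$C$ does not entail $\sigma\le\tau$ over arbitrary types;*
3. *$C$ does not entail $\sigma\le\tau$ over recursive types.*

*If $C$ has a solution in finite types, they are also equivalent to non-entailment over finite types.*

### 4.1 Adding a path to the constraints

Fix a word $w=a_1\cdots a_n\in A^*$ and labels $\alpha_1,\alpha_2$ with $\alpha_1\not\le^{\mathrm{pol}(w)}\alpha_2$. We extend $C$ to $C'=C[w,\alpha_1,\alpha_2]$ by two disjoint trees of *new* nodes. The nodes of $C$ are *old*.

For $d\in\{1,2\}$, tree $d$ has *spine nodes* $\nu^d_0,\dots,\nu^d_n$. For $i<n$, the node $\nu^d_i$ is an $f$-node whose $a_{i+1}$-child is $\nu^d_{i+1}$. The node $\nu^d_n$ has label $\alpha_d$. All remaining children of these nodes are distinct new variables. We add the inequalities

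$$\nu^1_0\le\sigma,\qquad \tau\le\nu^2_0 .$$

Every solution of $C'$ violates $\sigma\le\tau$, since otherwise the two new trees would be correctly ordered at $w$. Conversely, a solution of $C$ that violates $\sigma\le\tau$ does so at some path $w$ with some labels $\alpha_1,\alpha_2$. It then extends to a solution of $C[w,\alpha_1,\alpha_2]$ in which both new inequalities are equalities. By Proposition 3.1, each of statements (2) and (3) of Theorem 4.1 therefore says that some $C[w,\alpha_1,\alpha_2]$ is consistent.

To describe the closure of $C'$, we give each new node $\nu$ a sign $s(\nu)$ and a set $Z(\nu)$ of old nodes. Here ↑ and ↓ refer to $C$. At the roots, we put

$$s(\nu^1_0)=+,\quad Z(\nu^1_0)={\uparrow}\sigma,\qquad s(\nu^2_0)=-,\quad Z(\nu^2_0)={\downarrow}\tau .$$

For a child, $s(\nu_a)=s(\nu)\,\mathrm{pol}(a)$. The set $Z(\nu_a)$ is ${\uparrow}(Z(\nu)_a)$ if $s(\nu_a)=+$, and ${\downarrow}(Z(\nu)_a)$ otherwise.

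Two new nodes $\nu,\nu'$ *meet* if they have opposite signs and $Z(\nu)\cap Z(\nu')\neq\emptyset$. We write $\nu_p$ for the descendant of $\nu$ along $p\in A^*$, if it exists.

**Lemma 4.2.** *The relation $\le_{C'}$ consists of $\le_C$, the reflexive pairs, and the following pairs:*

- *(i) $\nu\le^{s(\nu)}u$, for new $\nu$ and $u\in Z(\nu)$;*
- *(ii) $\nu_p\le^{s(\nu_p)}\nu'_p$, whenever $\nu,\nu'$ meet and both descendants exist.*

*Proof.* All these pairs follow by transitivity and decomposition. The listed relation contains the inequalities of $C'$, and it is closed under decomposition by the definitions of $s$ and $Z$.

It remains to check transitivity. Apart from reflexive pairs, a new node of sign $+$ occurs only on the smaller side, and one of sign $-$ only on the larger side. So the middle node of a nontrivial use of transitivity is old. If exactly one outer node is new, we obtain a pair (i), because $Z(\nu)$ is closed in the appropriate direction. If both outer nodes are new, they meet, and we obtain a pair (ii) with $p=\varepsilon$. ∎

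**Lemma 4.3.** *The set $C'$ is inconsistent iff one of the following holds:*

- *(a) some spine node $\nu$ with label $\alpha$ and some $u\in Z(\nu)$ with label $\beta$ satisfy $\alpha\not\le^{s(\nu)}\beta$;*
- *(b) $\nu^1_i$ and $\nu^2_i$ meet for some $i$;*
- *(c) for some $i<j$ and $d,d'\in\{1,2\}$, the nodes $\nu^d_i$ and $\nu^{d'}_j$ meet, $a_{j+1}\cdots a_n$ is a prefix of $a_{i+1}\cdots a_n$, and $\alpha_{d'}\not\le^{s(\nu^{d'}_n)}f$.*

*Proof.* The set $C$ is consistent, and the only labelled new nodes are spine nodes. Thus (a) describes the inconsistent pairs of form (i).

A pair (ii) of labelled nodes comes from spine nodes $\nu^d_i,\nu^{d'}_j$ that meet, where we may assume $i\le j$, and from a common prefix $p$ of $a_{i+1}\cdots a_n$ and $a_{j+1}\cdots a_n$.

If $i=j$, then $d\neq d'$. Taking the longest $p$ requires $\alpha_1\le^{\mathrm{pol}(w)}\alpha_2$, which is false. This is (b).

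If $i<j$, both descendants have label $f$ unless $p=a_{j+1}\cdots a_n$. For this $p$, the pair is inconsistent exactly as stated in (c). ∎

### 4.2 Proof of Theorem 4.1

We construct one instance for each sign $e$ and each pair of labels with $\alpha_1\not\le^e\alpha_2$.

After reading $a_1\cdots a_i$, the DFA stores $\mathrm{pol}(a_1\cdots a_i)$, the sets $Z(\nu^1_i)$ and $Z(\nu^2_i)$, and a bit recording whether (a) or (b) has occurred at an index below $i$. These data can be updated letter by letter. The DFA accepts if the stored sign is $e$, the bit is off, and neither (a) nor (b) occurs at the current index when the two current nodes have labels $\alpha_1,\alpha_2$.

For an accepted word, $s(\nu^1_n)=e$ and $s(\nu^2_n)=-e$. Moreover, whether $\nu^d_i$ and $\nu^{d'}_j$ meet depends only on $d,d'$ and on the states after $i$ and $j$ letters. Let $R$ contain the pairs of states for which some $d,d'$ satisfy the meeting condition and the label condition of (c).

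By Lemma 4.3, a word $w$ solves this instance iff $\mathrm{pol}(w)=e$ and $C[w,\alpha_1,\alpha_2]$ is consistent. This proves the equivalence of (1), (2) and (3).

Now suppose that $C$ has a solution in finite types, so that all types $\theta_C(u)$ are finite. Non-entailment over finite types clearly implies (2). For the converse, let $C'=C[w,\alpha_1,\alpha_2]$ be consistent. It suffices to show that $\theta_{C'}(u)$ is finite for every old node $u$.

Follow the bounds $(L,U)$ that define $\theta_{C'}(u)$ along a path. By Lemma 4.2, the new nodes in $L$ have sign $+$ and those in $U$ have sign $-$. A new node of sign $+$ has no other node below it, and one of sign $-$ has no other node above it. So the old nodes in $(L,U)$ form exactly the bound computed in $C$ along the same path.

Since $\theta_C(u)$ is finite, one of the two components contains no old $f$-node after a number of steps that is bounded independently of the path. The components that descend from it contain only new nodes, whose depths increase at each step. They are empty after at most $n+2$ further steps. Hence $\theta_{C'}(u)$ has bounded height. ∎

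**Example 4.4.** In both parts of Example 3.2, let $w\ne\varepsilon$. Then $\nu^1_0$ meets $\nu^2_1$ at $\xi$, and $\nu^2_0$ meets $\nu^1_1$ at $\zeta$. Also $\alpha_1=\top$ or $\alpha_2=\bot$. Thus (c) applies whenever $a_2\cdots a_n$ is a prefix of $w$. This excludes every nonempty word over one letter, but not the word $12$. The empty word is excluded by (a).

**Remark 4.5.** We used the restriction to one constructor in the last paragraph of the proof of Lemma 4.3. With two constructors, two spine nodes can also conflict in the middle of $w$. The forbidden overlaps are then no longer tied to the end of the word.

## 5. Decidability via Nielsen Transformation

Theorem 1.1 follows from Proposition 3.1, Theorem 4.1 and the next result.

**Theorem 5.1.** *Overlap Avoidance is decidable.*

### 5.1 Overlap systems

We first generalise the problem so that it is preserved by the transformation. Fix a finite set $Q$ and a state $q_0\in Q$. An *overlap system* $\mathcal S$ consists of:

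- a finite alphabet $B$ with a distinguished *end letter* $\#$;
- for each $b\in B$, a partial map $q\mapsto b\cdot q$ on $Q$, called the *action* of $b$;
- for all $b,b'\in B$, a set $K(b,b')\subseteq Q\times Q$ of *conflicts*;
- a set $I\subseteq Q$.

Words act from right to left, so that $(bv)\cdot q=b\cdot(v\cdot q)$.

A *candidate* is a word $t=t_0\cdots t_n\in(B\setminus\{\#\})^*\#$. For positions $i,j\in\{0,\dots,n\}$, we write

$$i\sqsubset j\quad\text{iff}\quad i<j\ \text{ and }\ t[0,i)\text{ is a suffix of }t[0,j).$$

We write $i\sqsubseteq j$ if $i\sqsubset j$ or $i=j$. The relation $\sqsubset$ is transitive, and the predecessors of each position form a chain. It is thus the ancestor relation of a tree with root $0$, namely the failure tree of Knuth, Morris and Pratt [KMP77]. It is determined by the rules

$$0\sqsubset j\ \text{ for } j>0,\qquad i+1\sqsubset j+1\iff i\sqsubset j\ \text{ and }\ t_i=t_j. \tag{1}$$

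Let $r_i=(t_{i+1}\cdots t_n)\cdot q_0$ be the state to the right of position $i$. The candidate $t$ is a *witness* if $t\cdot q_0$ is defined and belongs to $I$, and

$$(r_i,r_j)\notin K(t_i,t_j)\qquad\text{for all } i\sqsubset j. \tag{2}$$

We call (2) the *test* of the pair $(i,j)$.

**Lemma 5.2.** *From an instance of Overlap Avoidance, one can compute an overlap system that has a witness iff the instance is positive.*

*Proof.* Add $\#$ to the alphabet of the DFA. Put $a\cdot q=\delta(q,a)$, $\#\cdot q=q$, $I=F$, and

$$K(b,b')=\{(q,q') : (b'\cdot q',\ b\cdot q)\in R\}.$$

Let $t$ be the reversal of $w$, followed by $\#$. Then $t\cdot q_0=\delta(w)$. The factorisations $w=pxy$ with $x\neq\varepsilon$ and $y$ a prefix of $xy$ correspond to the pairs $i\sqsubset j$, by $i=|y|$ and $j=|xy|$. For such a pair, $t_j\cdot r_j=\delta(p)$ and $t_i\cdot r_i=\delta(px)$. So its test says that $(\delta(p),\delta(px))\notin R$. ∎

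### 5.2 An accelerated Nielsen step

Condition (2) compares $t$ with each of its proper nonempty suffixes, up to and including their first difference. Let $c$ be the first letter of $t$. If a suffix does not begin with $c$, its comparison ends at once. Otherwise, we cancel $c$ on both sides and continue. Only positions that follow a $c$ then start comparisons, so the blocks between these positions can be treated as single letters. This grouping is Lazard elimination [Lot83], and is also the coding by return words of [Dur98].

Choose a letter $c\ne\#$ and a state $r$ with $c\cdot r\in I$. Let $Y$ be a finite subset of the prefix code

$$(B\setminus\{c,\#\})^*\,\{c,\#\}$$

that contains exactly one word ending in $\#$. We define a system $\mathcal S'=\mathcal S[c,r,Y]$ over the same $Q$ and $q_0$ as follows.

- The alphabet is $Y$. The end letter is the word ending in $\#$.
- For $b\in B$, restrict the action of $b$ to those states $q$ with $(r,q)\notin K(c,b)$. The action of $y\in Y$ is the composition of the restricted actions of its letters.
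- The set $K'(y,y')$ contains $(q,q')$ iff there are factorisations $y=pbv$ and $y'=pb'v'$, with $b,b'\in B$, such that $(v\cdot q,\ v'\cdot q')\in K(b,b')$. Here the actions are those of $\mathcal S$, and both values must be defined.
- $I'=\{r\}$.

We write $\mathcal S\Rightarrow\mathcal S'$. Let $\varphi:Y^*\to B^*$ be the morphism that spells out each letter of $Y$.

**Lemma 5.3.** *Let $t'$ be a candidate of $\mathcal S'$, and let $t=c\,\varphi(t')$. Then $t'$ is a witness of $\mathcal S'$ iff $t$ is a witness of $\mathcal S$ and $\varphi(t')\cdot q_0=r$.*

*Proof.* Both sides imply that $\varphi(t')\cdot q_0=r$ in $\mathcal S$, so assume this. Then $r_0=r$ and $t\cdot q_0\in I$.

By the definition of the restricted actions, $t'\cdot q_0$ is defined in $\mathcal S'$ iff $t$ passes all tests $(0,j)$. In that case $t'\cdot q_0=r\in I'$, and the states between the letters of $t'$ are the same in both systems.

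Consider the remaining pairs $i\sqsubset j$ of $t$, for which $i\geq1$. They belong to the proper suffixes of $t$ that begin with $c$. These are exactly the words $c\,\varphi(t'')$, where $t''$ is a proper nonempty suffix of $t'$. For a given $t''$, the tests compare $\varphi(t')$ with $\varphi(t'')$ at every position up to and including their first difference.

Since $Y$ is a prefix code, this difference lies inside the first pair of different letters of $t'$ and $t''$. The set $K'(y,y')$ collects precisely the tests that fall inside an aligned pair $y,y'$ of letters. Hence $t$ passes its remaining tests iff $t'$ passes all its tests. ∎

There are in general infinitely many choices of $Y$. The next lemma summarises their effects, and plays the role that loop acceleration has in [LM21]. We identify systems that differ only in the names of their letters.

**Lemma 5.4.** *Given systems $\mathcal S$ and $\mathcal T$, it is decidable whether $\mathcal S\Rightarrow\mathcal T$.*

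*Proof.* Let $\mathcal T$ have $k$ letters. For each of the finitely many choices of $c$ and $r$ for which the set $I$ of $\mathcal T$ is $\{r\}$, we look for distinct words $y_1,\dots,y_k$ that realise the letters of $\mathcal T$.

Membership in the code, the last letter of $y_i$, and the action of $y_i$ are regular conditions on $y_i$. For fixed $q,q'$, the condition $(q,q')\in K'(y_i,y_j)$ is synchronous: an automaton reads a common prefix, reads two letters $b,b'$, and checks regular conditions on the two remainders. The required tuples therefore form a Boolean combination of synchronous relations, whose emptiness is decidable. ∎

### 5.3 Bounding the alphabet

The step $\Rightarrow$ keeps $Q$ fixed, but may increase the number of letters. The following proposition replaces the fact that quadratic equations do not grow.

**Proposition 5.5.** *There is a number $N$, computable from $|Q|$ alone, with the following property. If an overlap system over $Q$ has a witness, then it has a witness of the same length that uses at most $N$ distinct letters.*

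Call a position $j$ of a candidate *fresh* if $t_i\ne t_j$ for all $i\sqsubset j$. The root $0$ is fresh. The fresh positions, ordered by $\sqsubset$, form the *fresh tree*. We first bound the depth of this tree, and then fold it.

**Lemma 5.6.** *Let $t$ be a witness with the least number of pairs $i\sqsubset j$ among the witnesses of its length. Then every chain of fresh positions of $t$ has at most $|Q|^2+1$ elements.*

*Proof.* Suppose that $m_1\sqsubset\cdots\sqsubset m_k$ are fresh and $k\ge|Q|^2+2$. For $h<k$, define

$$O_h=\{j : m_h\sqsubseteq j,\ t_j=t_{m_h}\},\qquad T_h=\{(r_j,\ t_j\cdot r_j) : j\in O_h\}.$$

Thus $O_h$ contains the last positions of the occurrences of $t_0\cdots t_{m_h}$ in $t$, and $T_h$ contains the transitions taken at these positions. Since $m_h<m_k$, no position in $O_h$ carries $\#$.

The $k-1$ sets $T_h\cup\cdots\cup T_{k-1}$ are nonempty nested subsets of $Q\times Q$. As $k-1>|Q|^2$, two consecutive ones are equal. So there is an $h\le k-2$ with

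$$T_h\subseteq T_{h+1}\cup\cdots\cup T_{k-1}.$$

Put $m=m_h$ and $J=O_h\setminus\{m\}$. For each $j\in J$, choose a position $g(j)\in O_{h'}$, for some $h'$ with $h<h'<k$, that takes the same transition as $j$. We have $m\sqsubset m_{h'}\sqsubseteq g(j)$ and $t_{g(j)}=t_{m_{h'}}$, and $m_{h'}$ is fresh. Therefore

$$i\sqsubset g(j)\ \text{ and }\ t_i\ne t_{g(j)}\qquad\text{for all } i\sqsubseteq m. \tag{3}$$

Define a candidate $t'$ by putting $t'_j=t_{g(j)}$ for $j\in J$, and $t'_j=t_j$ otherwise. Each replacement preserves the transition at its position. By induction from the right, $t'$ has the same states $r_i$ as $t$, and $t'\cdot q_0=t\cdot q_0$. No position up to $m$ is changed.

Let $\sqsubset'$ be the relation of $t'$. We claim that

$$i\sqsubset' j\quad\Longrightarrow\quad i\sqsubset j\ \text{ and }\ i\le m. \tag{4}$$

We use induction on $i$. The case $i=0$ is clear. Suppose that $i+1\sqsubset' j+1$. By (1), we have $i\sqsubset' j$ and $t'_i=t'_j$. By induction, $i\sqsubset j$ and $i\le m$, so $t'_i=t_i$.

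Assume that $j\in J$. Then $i$ and $m$ are both predecessors of $j$, so $i\sqsubseteq m$. By (3), $t'_j=t_{g(j)}\ne t_i=t'_i$, a contradiction. Hence $j\notin J$, which gives $t_i=t_j$ and so $i+1\sqsubset j+1$. Moreover $i\neq m$, since otherwise $j$ would belong to $J$. Thus $i+1\le m$, which proves (4).

We now check the test of a pair $i\sqsubset' j$. By (4), $i\sqsubset j$ and $t'_i=t_i$.

- If $j\notin J$, the test is the test of $(i,j)$ in $t$.
- If $j\in J$, then $i\sqsubseteq m$ as above, so $i\sqsubset g(j)$ by (3). Since $t'_j=t_{g(j)}$ and $r_j=r_{g(j)}$, the test is the test of $(i,g(j))$ in $t$.

In both cases the test passes, so $t'$ is a witness. By (4), the relation $\sqsubset'$ is contained in $\sqsubset$. It omits the pair $(m_{k-1},m_k)$, because $m_{k-1}>m$. This contradicts the choice of $t$. ∎

The folding argument below is the one used to bound the cores of graphs of bounded tree-depth [NO06].

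*Proof of Proposition 5.5.* Choose a witness $t$ of the given length as in Lemma 5.6, and put $D=|Q|^2+1$.

The *origin* $o(j)$ of a position $j$ is the least $i\sqsubseteq j$ with $t_i=t_j$. It is fresh. If $i\sqsubset j$, then $o(i)$ and $o(j)$ both lie on the path from the root to $j$. So they are comparable, and

$$t_i=t_j\iff o(i)=o(j). \tag{5}$$

Let $m$ be fresh, and let $0=m_1\sqsubset\cdots\sqsubset m_h=m$ be its path in the fresh tree. The *colour* of $m$ records the action of $t_m$, whether $t_m=\#$, and the sequence

$$\big(K(t_{m_l},t_m),\ K(t_m,t_{m_l})\big)_{1\le l\le h}.$$

Since $h\le D$, the number of colours is at most

$$M=2D\,(|Q|+1)^{|Q|}\,2^{2D|Q|^2}.$$

Define the *class* of $m$, from the leaves upwards, as its colour together with the set of classes of its children in the fresh tree. Put $\kappa_1=M$ and $\kappa_{l+1}=M\,2^{\kappa_l}$. There are at most $\kappa_D$ classes.

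We define a class-preserving map $\pi$ on the fresh tree, from the root downwards. Put $\pi(0)=0$. If $m'$ is a child of $m$, let $\pi(m')$ be the least child of $\pi(m)$ that has the class of $m'$. Such a child exists because $m$ and $\pi(m)$ have the same class.

The image of $\pi$ is a subtree with at most $D$ levels, in which each node has at most one child of each class. It therefore has at most $N=(\kappa_D+1)^D$ nodes.

Put $\psi(m)=t_{\pi(m)}$. The map $\pi$ preserves colours and sends the path to $m$ bijectively onto the path to $\pi(m)$. Consequently:

- (A) $\psi(m)$ has the same action as $t_m$, and $\psi(m)=\#$ iff $t_m=\#$;
- (B) if $m,m'$ are comparable or equal, then $K(\psi(m),\psi(m'))=K(t_m,t_{m'})$;
- (C) if $m\sqsubset m'$, then $\psi(m)\ne\psi(m')$, because $\pi(m)\sqsubset\pi(m')$ and $\pi(m')$ is fresh.

Define $t'_j=\psi(o(j))$ for every position $j$. The word $t'$ uses at most $N$ letters. By (A), it is a candidate with the same states as $t$, and $t'\cdot q_0\in I$.

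For $i\sqsubset j$, (5) and (C) show that $t'_i=t'_j$ iff $t_i=t_j$. By induction using (1), the words $t$ and $t'$ therefore have the same relation $\sqsubset$. By (B), $K(t'_i,t'_j)=K(t_i,t_j)$ for all $i\sqsubset j$. Hence $t'$ passes all tests and is a witness. ∎

### 5.4 The decision procedure

*Proof of Theorem 5.1.* Let $\mathcal S_0$ be the system given by Lemma 5.2, and let $N$ be given by Proposition 5.5. The *proof graph* has as nodes $\mathcal S_0$ and all systems over $Q$ and $q_0$ with at most $N$ letters. Its edges are given by $\Rightarrow$. It is finite, and it is computable by Lemma 5.4.

Call a system *solved* if its end letter alone is a witness, that is, if $\#\cdot q_0\in I$. We claim that a node has a witness iff it can reach a solved node. This gives the decision procedure.

If a solved node is reachable, Lemma 5.3 carries its witness back along the path.

For the converse, we use induction on the length of a witness $t$ of a node $\mathcal S$. If $t=\#$, then $\mathcal S$ is solved. Otherwise, let $c=t_0$ and $r=r_0$. Cut $t_1\cdots t_n$ after every occurrence of $c$, and let $Y_0$ be the set of resulting blocks. Then $t=c\,\varphi(t')$ for a candidate $t'$ of $\mathcal S[c,r,Y_0]$ with $|t'|<|t|$. By Lemma 5.3, $t'$ is a witness.

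By Proposition 5.5, the system $\mathcal S[c,r,Y_0]$ has a witness of length $|t'|$ whose letters form a set $Y\subseteq Y_0$ with $|Y|\le N$. This set contains the end letter, and $\mathcal S[c,r,Y]$ is the restriction of $\mathcal S[c,r,Y_0]$ to $Y$. So $\mathcal S[c,r,Y]$ is a successor of $\mathcal S$ in the proof graph and has a witness shorter than $t$. By induction, it reaches a solved node. ∎

*Proof of Theorem 1.1.* Use Proposition 3.1 to decide whether $C$ has a solution in the chosen class of types. If it has none, entailment holds. Otherwise, compute the instances of Theorem 4.1 and decide each of them by Theorem 5.1. Entailment holds iff all of them are negative. ∎

## 6. Conclusion

We have shown that non-structural subtype entailment is decidable for one constructor of arbitrary arity and variance. The word equations that Niehren and Priesnitz found behind this problem occur under a negation and a universal quantifier. They nevertheless admit a finite Nielsen proof graph, because the alphabet can be reduced after each step without lengthening the witness.

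Several questions remain. Our bound $N$ is a tower of exponentials of height $O(|Q|^2)$, whereas the known lower bound for entailment is PSPACE-hardness. Does a much smaller alphabet suffice? Next, can the method handle two constructors, such as $\times$ together with $\to$? By Remark 4.5, this calls for a version of Lemma 5.6 for repeated factors that need not be prefixes. Finally, our result does not cover existential quantifiers on the right of an entailment, which arise when constrained type schemes are compared [TS96].
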